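\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}

\title{Universality of the Cones of Cycles on Hilbert Schemes of Points on the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which convex cones occur as rational linear sections of the nef cones of cycles on the Hilbert schemes $\PP^{2[n]}$. They are exactly the pointed cones cut out by a recursively enumerable set of rational inequalities, and they include every nef cone of every smooth complex projective variety. In particular, for each large $n$, no algorithm decides whether a cycle class on $\PP^{2[n]}$ is nef.
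\end{abstract}

\maketitle

\section{Introduction}

The Hilbert scheme $\PP^{2[n]}$ of $n$ points on the plane is one of the few moduli spaces whose cones of divisors are known completely. It is a Mori dream space of Picard number two \cite{ABCH}. Its nef cone was found in \cite{LQZ} and its effective cone in \cite{Hu,CHW}. One would like a similar description of the pseudoeffective cone $\Eff_k(\PP^{2[n]})$ of $k$-dimensional cycles and of its dual, the nef cone $\Nef^k(\PP^{2[n]})$.

Ryan and Stathis \cite{RS} began this program by computing both cones for $n=3$ and $k=2,3$. Analogous computations were made for two points in projective space by Ryan \cite{Ry} and for three points in $\PP^3$ by Moreland \cite{Mo}. In each case the automorphism group has finitely many orbits, and the cones are rational polyhedral. On other varieties, cones of higher codimension cycles can fail to be polyhedral. This happens on abelian varieties and on some Mori dream spaces \cite{DELV}, on moduli spaces of curves \cite{CC}, and on blow ups of projective space \cite{CLO,LU}.

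We show that for large $n$ the cones of $\PP^{2[n]}$ contain every cone that they possibly could. Call a cone $K\subset\RR^m$ \emph{enumerably defined} if
\[K=\{w\in\RR^m : w\cdot v\geq 0\text{ for all }v\in\Sigma\}\]
for a recursively enumerable set $\Sigma\subset\ZZ^m$, that is, a set whose elements can be listed by an algorithm. Call it \emph{pointed} if it contains no line. A \emph{rational linear section} of a cone is its preimage under an injective linear map defined over $\QQ$.

\begin{thm}\label{thm:main}
For every $m$ there is a constant $c(m)$ with the following property. Suppose that
\[n+c(m)\leq k\leq 2n-c(m).\]
Then a cone $K\subset\RR^m$ is a rational linear section of $\Nef^k(\PP^{2[n]})$ if and only if it is pointed and enumerably defined.
\end{thm}

Dually, the closures of the images of $\Eff_k(\PP^{2[n]})$ under rational linear surjections onto $\RR^m$ are exactly the full-dimensional closed cones generated by recursively enumerable subsets of $\ZZ^m$. This is a form of Murphy's law \cite{Va} for cones of cycles. Note that a single Hilbert scheme serves for all cones of a given dimension. The theorem has the following consequences.

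\begin{thm}\label{thm:cons}
\begin{enumerate}
\item For every smooth complex projective variety $Y$ and every $j$, the cone $\Nef^j(Y)$ is a rational linear section of a nef cone of cycles on $\PP^{2[n]}$ for all large $n$.
\end{enumerate}
If $n+c(3)\leq k\leq 2n-c(3)$, then the following also hold.
\begin{enumerate}\setcounter{enumi}{1}
\item No algorithm decides whether an integral class of codimension $k$ on $\PP^{2[n]}$ is nef.
\item The cones $\Nef^k(\PP^{2[n]})$ and $\Eff_k(\PP^{2[n]})$ are not semialgebraic.
\item If $x\in\RR$ is the supremum of a recursively enumerable set of rational numbers, then there are integral classes $\alpha,\beta$ of codimension $k$ such that $\alpha+s\beta$ is nef exactly when $s\geq x$. For instance, $x$ can be $\pi$, and it can be noncomputable.
\end{enumerate}
\end{thm}

Thus the computation of \cite{RS} cannot be carried out in all codimensions for even one large value of $n$. Both theorems come from an explicit criterion for nefness on a linear subspace of classes. Let $\cP_d$ be the space of real polynomials in $u_1,\dots,u_d$ of degree at most two in each variable, with a fixed norm.

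\begin{thm}\label{thm:poly}
Let $d\geq2$ and $n+9d\leq k\leq 2n-2^{10d+1}$. There are a linear map $\Phi\colon\cP_d\to N^k(\PP^{2[n]})$ and a nef class $\eta$, both defined over $\QQ$, such that the following hold for all $g\in\cP_d$.
\begin{enumerate}
\item If $g\geq0$ on $\ZZ^d$, then $\Phi(g)+s\eta$ is nef for all $s\geq\|g\|$.
\item If $\Phi(g)+s\eta$ is nef for some $s\in\RR$, then $g\geq0$ on $\ZZ^d$.
\end{enumerate}
\end{thm}

We have not tried to optimize the constants, and the method says nothing about $k\leq n$.

The cycles which prove (2) are easy to describe. The blow up of nine general points carries a sequence of $(-1)$-curves $C_v$ whose classes are quadratic in $v\in\ZZ$. Given $u\in\ZZ^d$, take $d$ groups of ten points, and require the tenth point of the $t$-th group to lie on the curve $C_{u_t}$ determined by the other nine. Now place punctual schemes of different lengths at these points, so that the Hilbert scheme can tell them apart.

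The work lies in (1), which is an inequality for all subvarieties of $\PP^{2[n]}$. Put $r=k-n$. Our cycles contain no scheme through $r+1$ general points, and a nef class $\delta$ measures the failure of this condition. We show that an arbitrary subvariety $W$ behaves like a combination of families of products of curves, with an error which is \emph{linear} in $\delta\cdot W$. A fixed multiple of $\delta$ then absorbs all errors.

Several ideas are borrowed. Lemma \ref{lem:vertical} is a quantitative relative, for rational fibers, of results of Fulger and Lehmann \cite{FL2} on a conjecture of Debarre, Jiang, and Voisin \cite{DJV}, and it uses the argument of Bloch and Srinivas \cite{BS}. Our test cycles are those of the Grojnowski--Nakajima basis \cite{Nak}. The device of feeding integers into a convex problem through several copies of an infinite polygon appears in work of Hatami and Norine on graph densities \cite{HN}.

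Section 2 collects what we need about degrees of cycles, the Hilbert--Chow morphism, and Diophantine sets. Section 3 approximates arbitrary subvarieties by unions of Hilbert--Chow fibers, and Section 4 estimates the intersection numbers of these. Section 5 treats cycles on powers of a rational surface. Section 6 proves Theorem \ref{thm:poly}, and Section 7 deduces Theorems \ref{thm:main} and \ref{thm:cons}.

\section{Preliminaries}

\subsection{Cones of cycles and degrees}
We work over $\mathbb{C}$, and varieties are irreducible. For a smooth projective variety $V$, let $N_k(V)$ and $N^k(V)$ be the real vector spaces of cycles of dimension and codimension $k$ modulo numerical equivalence. We fix norms on them. The cone $\Eff_k(V)$ is the closed convex cone generated by subvarieties, and $\Nef^k(V)$ is its dual. The nef cone is pointed because subvarieties span $N_k(V)$. See \cite{FL1} for background.

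We write $x\lesssim y$ if $x\leq Cy$ for a constant $C$ which does not depend on the cycle under consideration, and $x=O(y)$ if $|x|\lesssim y$. We use two standard facts.
\begin{enumerate}
\item[(P1)] On a smooth projective variety with an ample divisor $A$, every effective cycle satisfies $\|W\|\lesssim\deg_AW$. To see this, represent a basis of the dual space by smooth forms and compare them with a power of a K\"ahler form.
\item[(P2)] Let $L$ and $L'$ be nef divisors on a projective variety, with $L'$ big. Then $W\cdot L\cdot\omega\lesssim W\cdot L'\cdot\omega$ for all subvarieties $W$ not contained in a certain proper closed subset and all products $\omega$ of nef divisors. Indeed, $CL'-L$ is effective for some $C$ by Kodaira's lemma.
\end{enumerate}

\begin{lem}\label{lem:degree}
Let $f\colon V\to B$ be a morphism of projective varieties, let $A$ be ample on $V$, and let $H$ be the pullback of an ample divisor on $B$. Let $e\leq w$. If a $w$-dimensional subvariety $W\subset V$ contains a point at which the fiber of $f$ has dimension at most $e$, then
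\[W\cdot A^w\lesssim W\cdot A^eH^{w-e}.\]
\end{lem}

\begin{proof}
By Noetherian induction, we may fix a subvariety $V_1\subset V$ and treat only those $W\subset V_1$ which are not contained in some proper closed subset of $V_1$. If there are any such $W$, then $\dim V_1-\dim f(V_1)\leq e$. So some projective birational model $V'\to V_1$ has a morphism to $\PP^e\times B$ over $B$ which is generically finite onto its image. Let $\xi$ be the hyperplane class of $\PP^e$. Both $A$ and $\xi+H$ are big and nef on $V'$, and $\xi^{e+1}=0$. Applying (P2) to the strict transform of $W$ gives
\[W\cdot A^w\lesssim W\cdot(\xi+H)^w\lesssim W\cdot(\xi+H)^eH^{w-e}\lesssim W\cdot A^eH^{w-e}.\qedhere\]
\end{proof}

\subsection{The Hilbert--Chow morphism}
From now on $X=\PP^{2[n]}$, and $\pi\colon X\to\operatorname{Sym}^n\PP^2$ is the Hilbert--Chow morphism. Let $P_a$ be the reduced scheme of subschemes of length $a$ supported at a given point. By \cite{Br}, it is irreducible of dimension $a-1$ and the curvilinear schemes are dense in it. In particular it is rational. If the points $x_j$ are distinct, then an analytic neighborhood of $\pi^{-1}(\sum n_jx_j)$ is a product of open subsets of the $\PP^{2[n_j]}$.

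A \emph{type} is a tuple $\mu=(\mu_1,\dots,\mu_l)$ of positive integers with sum $n$. Its length is $l=l(\mu)$. A type $\nu$ is a \emph{coarsening} of $\mu$ if it is obtained from $\mu$ by adding entries together and reordering; the trivial case is allowed.

Let $U\subset(\PP^2)^l$ be the set of tuples of distinct points. For a subvariety $\Gamma\subset(\PP^2)^l$ which meets $U$, let $X_\mu(\Gamma)$ be the closure of
\[\bigcup_{z\in\Gamma\cap U}\pi^{-1}(\mu_1z_1+\dots+\mu_lz_l).\]
Translations in affine charts identify these fibers with $\prod P_{\mu_i}$, Zariski locally on $U$. So $X_\mu(\Gamma)$ is irreducible of dimension $\dim\Gamma+n-l$. We call such subvarieties \emph{full}.

If $\Lambda,\Lambda'\subset\PP^2$ are transverse linear subspaces of complementary dimensions, then on $\PP^{2[a]}$ we have
\begin{equation}\label{eqn:ES}
X_{(a)}(\Lambda)\cdot X_{(a)}(\Lambda')=(-1)^{a-1}a.
\end{equation}
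For the plane and a point this is \cite[Theorem 1.1]{ES}. For two lines it follows from the Heisenberg relations \cite[Chapters 8 and 9]{Nak}.

Let $h$ be the class of a line in $\PP^2$, and write $h_i$ for its pullback from the $i$-th factor of a product. Pulling $h$ and $h^2$ back to the universal family and pushing forward gives classes $H\in N^1(X)$ and $\Pi\in N^2(X)$. They are the classes of schemes meeting a line and of schemes containing a point. The construction commutes with base change. Hence, on any variety parameterizing schemes with cycles $\sum\mu_iz_i$, where the $z_i$ are morphisms to $\PP^2$, we have
\begin{equation}\label{eqn:HPi}
H=\sum\mu_ih_i\qquad\text{and}\qquad\Pi=\sum\mu_ih_i^2.
\end{equation}

\subsection{Diophantine sets}
We use the universal form of the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Jo,Ma}. For each $m$ there is an integer polynomial $R(a,v,y)$ such that every recursively enumerable subset of $\ZZ^m$ equals
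\[\{v\in\ZZ^m : R(a,v,y)=0\text{ for some integer vector }y\}\]
for a suitable integer $a$. Below, $|\cdot|$ is the Euclidean norm.

\begin{lem}\label{lem:dioph}
For each $m$ there is a $d\geq\max(2,m)$ with the following property. Write $v(u)$ for the first $m$ coordinates of $u\in\ZZ^d$. For every recursively enumerable $\Sigma\subset\ZZ^m$, there is a nonnegative $Q\in\cP_d$ with integer coefficients such that
\begin{enumerate}
\item every element of $\Sigma$ equals $v(u)$ for some $u\in\ZZ^d$ with $Q(u)=0$, and
\item $Q(u)\geq|v(u)|$ for every $u\in\ZZ^d$ with $v(u)\notin\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Introduce a variable for each sum and product formed in evaluating $R$, and a copy of each variable which is to be squared. This turns $R=0$ into a system of equations of degree at most one in each variable, in a number of variables independent of $a$. Let $Q_0$ be the sum of their squares. With $m$ further variables $v'$, set
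\[Q=(1+|v'|^2)\,Q_0+|v-v'|^2.\]
Then (1) is clear. If $v\notin\Sigma$, then $Q_0\geq1$, so $Q\geq1+|v|^2/2\geq|v|$.
\end{proof}

\section{Approximation by full subvarieties}

For Sections 3 through 6, fix $d$, $n$, and $k$ as in Theorem \ref{thm:poly}. All implied constants may depend on them. Fix an ample divisor $A$ on $X$ and put
\[r=k-n,\qquad \delta=\Pi^{r+1}A^{k-2r-2}\in N^k(X).\]
Note that $k-2r-2=2n-k-2\geq0$. The class $\delta$ is nef by \eqref{eqn:HPi}, since the points of support can be ordered on a finite cover of any subvariety.

\begin{prop}\label{prop:approx}
For every $k$-dimensional subvariety $W\subset X$, there is a nonnegative combination $W'$ of full subvarieties of dimension $k$ such that $\|W-W'\|\lesssim\delta\cdot W$.
\end{prop}

We first prove a general statement about fibrations which are birationally trivial.

\begin{lem}\label{lem:vertical}
Let $e\geq1$ and $j\geq0$. Let $\sigma\colon V\to\PP^e\times B$ be a birational morphism of projective varieties such that all fibers of $V\to B$ have dimension $e$. Let $A$ be ample on $V$, and let $H$ be the pullback of an ample divisor on $B$. Then the following holds for every sufficiently large proper closed subset $V_0\subset V$.

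For each subvariety $W\not\subset V_0$ of dimension $j+e$, there are an effective $j$-cycle $\Gamma$ on $B$ and effective cycles $R_0,R_1$ on $V$ such that $W+R_1$ is rationally equivalent to $W'+R_0$. Here $W'$ is the strict transform of $\PP^e\times\Gamma$, no component of $W'$ lies in $V_0$, and
\[\deg_AR_i\lesssim W\cdot H^{j+1}A^{e-1}.\]
\end{lem}

\begin{proof}
Let $\xi$ be the hyperplane class of $\PP^e$, and let $c$ be the $A$-degree of a general fiber of $V\to B$. For a $(j+e)$-cycle $Y$ put $\Delta(Y)=Y\cdot H^{j+1}(\xi+H)^{e-1}$. We claim that, for $V_0$ large, all subvarieties $Y\not\subset V_0$ of this dimension satisfy
\begin{equation}\label{eqn:top}
Y\cdot H^jA^e=c\,Y\cdot H^j\xi^e+O(\Delta(Y)).
\end{equation}

To prove this, pass to a resolution $V'$ of $V$. The generic fiber of $V'\to B$ is smooth, projective, and rational, so its zero-cycles of degree zero vanish in the rational Chow group. By the localization sequence, $A^e-c\xi^e$ is therefore supported on a divisor $D$ pulled back from $B$, whose class we may take to be a multiple of $H$. After a further blow up, the components $D_i$ of $D$ are smooth, and $A^e-c\xi^e$ is a sum of pushforwards of fixed classes $\psi_i$ on the $D_i$. Replace $Y$ by its strict transform, which we may assume is not contained in $D$. Then $Y\cdot D_i\cdot H^j$ is an effective class on $D_i$. Let $A'$ be ample on $V'$. By (P1) on each $D_i$, followed by (P2),
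\[|Y\cdot H^j(A^e-c\xi^e)|\lesssim\sum_iY\cdot D_i\cdot H^jA'^{\,e-1}\lesssim Y\cdot H^{j+1}A'^{\,e-1}\lesssim\Delta(Y).\]
This proves \eqref{eqn:top}.

Enlarge $V_0$ so that $\sigma$ maps $V\setminus V_0$ isomorphically onto an open set $\Omega$. Given $W$, choose a general point $o\in\PP^e$, and let $\{o\}\times\Gamma$ be the fiber of $\sigma(W)$ over $o$. It is empty or reduced of pure dimension $j$. Its generic points lie in $\Omega$, and $\sigma(W)\to\PP^e$ is smooth at them.

Choose an affine chart of $\PP^e$ with origin $o$, and let $\gamma_t$ be multiplication by $t^{-1}$ on this chart. The flat limit of $\gamma_t\sigma(W)$ as $t\to0$ contains $\PP^e\times\Gamma$. Indeed, if $x\mapsto(x,b(x))$ is a local analytic section of $\sigma(W)\to\PP^e$ near $o$, then $(x,b(tx))$ lies on $\gamma_t\sigma(W)$ and tends to $(x,b(o))$.

Let $\cW\subset V\times\mathbb{A}^1$ be the strict transform of the total space of this family. For general $t$, its fiber $\cW_t$ is the strict transform of $\gamma_t\sigma(W)$ and is not contained in $V_0$. The fibers over $1$ and $0$ have the form
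\[\cW_1=W+R_1\qquad\text{and}\qquad\cW_0=W'+R_0\]
with $R_0$ and $R_1$ effective. All fibers are rationally equivalent.

The cycles $W$, $\cW_t$, and $W'$ have the same intersection number $\deg_H\Gamma$ with $H^j\xi^e$. Moreover, $\Delta(\cW_t)=\Delta(W)$ and $\Delta(W')=0$. Applying \eqref{eqn:top} to all three and subtracting, we find that $R_i\cdot H^jA^e\lesssim\Delta(W)$. Since all fibers of $V\to B$ have dimension $e$, Lemma \ref{lem:degree} gives $\deg_AR_i\lesssim\Delta(W)\lesssim W\cdot H^{j+1}A^{e-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
By Noetherian induction, we fix a subvariety $V_1\subset X$ and treat only those $W\subset V_1$ which are not contained in some proper closed subset. Let $\mu$ list the multiplicities of a general member of $V_1$. Put $l=l(\mu)$, $e=n-l$, and $j=l+r$, so that $k=j+e$. If $e=0$, we may assume that the general member of $W$ is reduced, and then $W$ is full. So assume that $e\geq1$.

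Let $V_2$ be a component of $V_1\times_{\operatorname{Sym}^n\PP^2}(\PP^2)^l$ which dominates $V_1$, where $(\PP^2)^l$ maps by $z\mapsto\sum\mu_iz_i$. Let $B$ be its image in $(\PP^2)^l$. The map $V_2\to V_1$ is finite and surjective, and the assertion is homogeneous in $W$. So we may replace $W$ by a subvariety of $V_2$ which maps onto it.

On $V_2$, the divisor $A$ is ample and $H$ is the pullback of an ample divisor on $B$. A nonzero monomial of degree $l+r+1$ in $h_1,\dots,h_l$ contains at least $r+1$ squares. Hence \eqref{eqn:HPi} gives
\begin{equation}\label{eqn:small}
W\cdot H^{j+1}A^{e-1}\lesssim\delta\cdot W.
\end{equation}

The general fiber of $V_2\to B$ is a closed subset of $\prod P_{\mu_i}$. If its dimension is less than $e$, then $\deg_AW\lesssim\delta\cdot W$ by Lemma \ref{lem:degree} and \eqref{eqn:small}, and we take $W'=0$.

Otherwise the general fiber is all of $\prod P_{\mu_i}$, so $V_2$ is birational over $B$ to $\PP^e\times B$. Take the closure of the graph of such a birational map and flatten it over a birational model $B'\to B$ \cite{RG}. This gives a birational model $V\to V_2$ to which Lemma \ref{lem:vertical} applies, with base $B'$. By (P2), the bound in that lemma is at most a constant times the left side of \eqref{eqn:small}. If $V_0$ is large enough, each component of the cycle $W'$ of the lemma maps onto a $k$-dimensional subvariety of some $X_\mu(\Gamma)$ with $\dim\Gamma=j$, hence onto $X_\mu(\Gamma)$ itself. We conclude by pushing forward to $X$ and applying (P1) to $R_0$ and $R_1$.
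\end{proof}

\section{Intersection numbers of full subvarieties}

\subsection{Families of fibers}
Let $\mu$ be a type of length $l$. Let $U'\subset(\PP^2)^l$ be the open set on which no three coordinates are equal. On $U'$ the diagonals $\{z_i=z_j\}$ meet transversally.

\begin{lem}\label{lem:model}
There is a smooth projective birational model $B_\mu\to(\PP^2)^l$ with the following properties.
\begin{enumerate}
\item The inverse image of each diagonal $\{z_i=z_j\}$ is a Cartier divisor $E_{ij}$.
\item Over $U'$, the model is the blow up of the diagonals.
\item The reduced fibers $\pi^{-1}(\sum\mu_iz_i)$ for $z\in U$ extend to a flat family $\cV_\mu\subset B_\mu\times X$.
\end{enumerate}
\end{lem}

\begin{proof}
Blow up the product of the ideals of the diagonals. The family over $U$ defines a rational map from this blow up to the Hilbert scheme of $X$. It suffices to show that the map is regular over $U'$, since we can then resolve the closure of its graph.

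If $l=2$, the indeterminacy locus has codimension at least two, is invariant under $\mathrm{PGL}(3)$, and lies in the exceptional divisor. This divisor is a single orbit, so the locus is empty. In general, near a point over $U'$, the local product structure of $X$ lets us extend the family as a product of the families for $l=1$ and $l=2$.
\end{proof}

We regard $\cV_\mu$ as a correspondence from $B_\mu$ to $X$. Thus $\cV_{\mu*}$ is flat pullback to $\cV_\mu$ followed by pushforward to $X$, and $\cV_\mu^*$ is its transpose. The fiber of $\cV_\mu$ at a point over $z$ is supported in $\pi^{-1}(\sum\mu_iz_i)$.

From now on, $\Gamma$ denotes a subvariety of $(\PP^2)^l$ of dimension $l+r$ which meets $U$. Its existence forces $l\geq r$. Let $\widetilde\Gamma\subset B_\mu$ be its strict transform, and put
\[[\Gamma]_\mu=\cV_{\mu*}\widetilde\Gamma\in N_k(X).\]
This is a positive integer multiple of the class of $X_\mu(\Gamma)$, and the multiple is at most $l!$.

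The multidegrees of $\Gamma$ are the numbers $\Gamma\cdot h^\beta\geq0$, where $\beta\in\{0,1,2\}^l$ has sum $l+r$. Either $\beta$ has exactly $r$ twos and no zeros, or it has at least $r+1$ twos. Let $a(\Gamma)$ be the sum of the multidegrees of the first kind, and let $\eps(\Gamma)$ be the sum of those of the second kind. Then $\eps(\Gamma)=0$ exactly when no projection of $\Gamma$ to $r+1$ factors is dominant.

\begin{lem}\label{lem:size}
We have $\|[\Gamma]_\mu\|\lesssim a(\Gamma)+\eps(\Gamma)$ and $\eps(\Gamma)\lesssim\delta\cdot[\Gamma]_\mu$. If $\eps(\Gamma)=0$, then $\delta\cdot[\Gamma]_\mu=0$.
\end{lem}

\begin{proof}
The first bound follows from (P1) on $B_\mu$ and Lemma \ref{lem:degree} with $e=0$. The last assertion follows from \eqref{eqn:HPi}. For the second bound we may assume that $l\geq r+2$, since otherwise $\eps(\Gamma)=0$. If $c>0$ is the $A$-degree of the fibers of $\cV_\mu$, then
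\[\eps(\Gamma)\leq c\,\Gamma\cdot\Pi^{r+1}H^{l-r-2}=[\Gamma]_\mu\cdot\Pi^{r+1}H^{l-r-2}A^{n-l}\lesssim\delta\cdot[\Gamma]_\mu.\qedhere\]
\end{proof}

\subsection{Test cycles}
Fix general points $p_1,\dots,p_r$ and general lines $L_{r+1},\dots,L_n$ in $\PP^2$. For a type $\nu$ of length at least $r$, set
\[\Lambda_\nu=\{p_1\}\times\dots\times\{p_r\}\times L_{r+1}\times\dots\times L_{l(\nu)}\qquad\text{and}\qquad T_\nu=X_\nu(\Lambda_\nu).\]
Then $T_\nu$ has dimension $n-r$, so it has codimension $k$. We also set
\[\theta_\mu=(-1)^{n-l(\mu)}\sum_\nu T_\nu,\]
where $\nu$ runs over the reorderings of $\mu$.

We have $T_\nu\cdot[\Gamma]_\mu=\cV_\mu^*T_\nu\cdot\widetilde\Gamma$. By the refined intersection product \cite[Chapter 8]{Fu}, the class $\cV_\mu^*T_\nu$ is represented by a cycle of dimension $l-r$ supported on the preimage in $B_\mu$ of
\begin{equation}\label{eqn:support}
\Big\{z\in(\PP^2)^l : \sum\mu_iz_i=\sum\nu_iw_i\text{ for some }w\in\Lambda_\nu\Big\}.
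\end{equation}

\begin{prop}\label{prop:test}
Let $\mu$ and $\nu$ be types of length at least $r$.
\begin{enumerate}
\item If $\nu$ is not a coarsening of $\mu$, then $T_\nu\cdot[\Gamma]_\mu=O(\eps(\Gamma))$.
\item We have $\theta_\mu\cdot[\Gamma]_\mu\geq a(\Gamma)-O(\eps(\Gamma))$.
\item There is a $\Gamma$ with $T_\mu\cdot[\Gamma]_\mu\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that two coordinates of $w$ in \eqref{eqn:support} are equal. Their common value is a point $x=L_i\cap L_j$, so some $r+1$ coordinates of $z$ are $p_1,\dots,p_r,x$. These form a general point of $(\PP^2)^{r+1}$. The corresponding part of the support therefore lies in finitely many smooth fibers $G$ of projections $B_\mu\to(\PP^2)^{r+1}$.

We claim that $\tau\cdot\widetilde\Gamma=O(\eps(\Gamma))$ for any fixed cycle $\tau$ of dimension $l-r$ on such a fiber. The normal bundle of $G$ is trivial, so the Gysin pullback of $\widetilde\Gamma$ to $G$ is effective \cite[Theorem 12.1]{Fu}. By (P1) on $G$, it suffices to bound its degree. This equals the degree of a general fiber of $\widetilde\Gamma\to(\PP^2)^{r+1}$. Every component of that fiber meets $U$. By Lemma \ref{lem:degree} with $e=0$, its degree is bounded by a constant times the degree of its image in $(\PP^2)^l$, which is $O(\eps(\Gamma))$. This proves the claim.

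If instead the coordinates of $w$ in \eqref{eqn:support} are distinct, then $\nu$ is a coarsening of $\mu$. Together with the claim, this proves (1).

Now let $\nu$ be a reordering of $\mu$. If the coordinates of $w$ are distinct, then $z$ is a permutation of $w$. So the rest of \eqref{eqn:support} is covered by finitely many products of $r$ general points and $l-r$ general lines. By Kleiman's transversality theorem, the preimage in $B_\mu$ of such a product is irreducible of dimension $l-r$, and its class is a monomial $h^\beta$ of the first kind. Hence
\[T_\nu\cdot[\Gamma]_\mu=\sum_\beta\kappa_{\nu,\beta}\,\Gamma\cdot h^\beta+O(\eps(\Gamma)),\]
where $\beta$ runs over the exponents of the first kind and $\kappa_{\nu,\beta}$ is independent of $\Gamma$.

To find $\kappa_{\nu,\beta}$, let $\Gamma_\beta$ be a product of general linear spaces of dimensions $\beta_1,\dots,\beta_l$. Then $\eps(\Gamma_\beta)=0$, so $\kappa_{\nu,\beta}=T_\nu\cdot[\Gamma_\beta]_\mu$. A member of $X_\mu(\Gamma_\beta)$ has at most $r$ points of support off the lines defining $\Gamma_\beta$. Thus $T_\nu$ and $X_\mu(\Gamma_\beta)$ meet over only finitely many cycles. Each is supported at $l$ distinct points, namely $p_1,\dots,p_r$ and points where the two sets of lines cross. By the local product structure and \eqref{eqn:ES}, each such cycle contributes $(-1)^{n-l}\prod\mu_i$ to $T_\nu\cdot X_\mu(\Gamma_\beta)$. There is at least one such cycle if $\nu$ begins with the entries $\mu_i$ for which $\beta_i=2$. Therefore $(-1)^{n-l}\kappa_{\nu,\beta}$ is a nonnegative integer, and it is positive for these $\nu$. This proves (2) and (3).
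\end{proof}

\section{Cycles on powers of a rational surface}

\subsection{Nine points}

\begin{lem}\label{lem:nine}
Let $S_0$ be the blow up of $\PP^2$ at nine very general points. There are a linear map $D\colon\cP_1\to N^1(S_0)$ defined over $\QQ$ and irreducible curves $C_v\subset S_0$ of positive degree, for $v\in\ZZ$, such that $D(g)\cdot C_v=g(v)$. If $g\geq0$ on $\ZZ$, then $D(g)$ is nef.
\end{lem}

\begin{proof}
Let $E_1,\dots,E_9$ be the exceptional curves, and let $F=3h-\sum E_i$ be the anticanonical class, which is nef. Put
\[C_v=(h-E_8-E_9)+v(E_1-E_2)+v^2F.\]
Then $F\cdot C_v=1$ and $C_v\cdot C_w=(v-w)^2-1$. On $S_0$, every integral class $C$ with $F\cdot C=1$ and $C^2=-1$ is represented by a unique smooth rational curve \cite{Nag}. So $C_v$ is such a curve, and its degree is $3v^2+1$. Define
\[D(1)=F,\qquad D(u)=\tfrac12(E_2-E_1),\qquad D(u^2)=C_0+F.\]
Then $D(g)\cdot C_v=g(v)$.

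Let $q_v=(u-v)(u-v-1)$. The class $D(2q_v)=C_v+C_{v+1}+F$ has degree zero on $C_v$ and $C_{v+1}$, so it is nef. It remains to see that every $g$ which is nonnegative on $\ZZ$ is a nonnegative combination of $1$ and the $q_v$. We may assume that $g$ is a monic quadratic. For some $v$, a convex combination $q$ of $q_{v-1}$ and $q_v$ has the same linear term as $g$. Since $q(v)=0$, the difference $g-q$ is the constant $g(v)\geq0$.
\end{proof}

\subsection{Products}
Let $S$ be the blow up of $\PP^2$ at $r\geq9d$ very general points. For $1\leq t\leq d$, let $J_t=\{9t-8,\dots,9t\}$. Apply Lemma \ref{lem:nine} to the points indexed by $J_t$ and pull back to $S$. This gives a map $D_t\colon\cP_1\to N^1(S)$. We define a linear map $\mathbf{D}\colon\cP_d\to N^d(S^d)$ by
\[\mathbf{D}\big(g_1(u_1)\cdots g_d(u_d)\big)=\prod_t\mathrm{pr}_t^*D_t(g_t).\]

Put $A_0=(r+2)h-\sum E_i$ and $A_i=A_0-E_i$ for $1\leq i\leq r$. These classes form a basis of $N^1(S)$. Since $h$ and all $h-E_i$ are nef, each $A_i$ is ample and each $2A_i-A_j$ is nef. For an effective $d$-cycle $Y$ on $S^d$, put
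\[\eps_S(Y)=\sum_tY\cdot h_t^2\cdot\Big(\sum_s\mathrm{pr}_s^*A_0\Big)^{d-2}.\]

\begin{prop}\label{prop:product}
If $g\geq0$ on $\ZZ^d$ and $\|g\|\leq1$, then $\mathbf{D}(g)\cdot Y\geq-C\eps_S(Y)$, where $C$ depends only on $r$ and $d$.
\end{prop}

\begin{proof}
We may assume that $Y$ is a subvariety. Write $\eps=\eps_S(Y)$ and
\[y(i_1,\dots,i_d)=Y\cdot\prod_t\mathrm{pr}_t^*A_{i_t},\qquad y_0=y(0,\dots,0).\]
All values of $y$ lie between $2^{-d}y_0$ and $2^dy_0$. If $y_0=0$, then $\mathbf{D}(g)\cdot Y=0$. So assume that $y_0>0$.

Fix all arguments of $y$ except the $s$-th and the $t$-th, and let $\omega$ be the product of the corresponding $d-2$ nef divisors. Choosing two values for each of the remaining arguments gives a $2\times2$ matrix $b$ of values of $y$. Consider the Gram matrix of the four corresponding divisors under the form $(L,L')\mapsto Y\cdot\omega\cdot L\cdot L'$. Its off-diagonal blocks are $b$ and $b^T$. Its diagonal blocks are $O(\eps)$, because a product of two divisors on $S$ is a multiple of $h^2$. Hence its eigenvalues are $\pm\sigma_1+O(\eps)$ and $\pm\sigma_2+O(\eps)$, where $\sigma_1\geq\sigma_2$ are the singular values of $b$. Since $Y$ is irreducible, the Hodge index theorem allows at most one positive eigenvalue. So $\sigma_2=O(\eps)$, and $\det b=O(y_0\eps)$.

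It follows that the ratio $y(\dots,i_t,\dots)/y(\dots,0,\dots)$ changes by $O(\eps/y_0)$ when any one of the other arguments is changed. Define effective curve classes on $S$ by
\[\gamma_t=y_0^{-1}\,\mathrm{pr}_{t*}\Big(Y\cdot\prod_{s\neq t}\mathrm{pr}_s^*A_0\Big).\]
The ratio equals $\gamma_t\cdot A_{i_t}$ when all other arguments are $0$, and it always lies between $1/2$ and $2$. Multiplying $d$ such ratios gives
\[y(i_1,\dots,i_d)=y_0\prod_t(\gamma_t\cdot A_{i_t})+O(\eps).\]
By linearity,
\[\mathbf{D}(g)\cdot Y=y_0\,\mathbf{D}(g)\cdot(\gamma_1\times\dots\times\gamma_d)+O(\eps).\]

By Lemma \ref{lem:nine}, the functional $q\mapsto D_t(q)\cdot\gamma_t$ is nonnegative on every $q\in\cP_1$ which is nonnegative on $\ZZ$. By duality of cones, it is a limit of nonnegative combinations of evaluations at integers. The tensor product of these $d$ functionals is then a limit of nonnegative combinations of evaluations at points of $\ZZ^d$. So the main term is nonnegative.
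\end{proof}

\section{Nef classes from polynomials}

In this section we prove Theorem \ref{thm:poly}.

\subsection{Labeling the points}
We define a type $\lambda$ of length $r+d$. Call the indices $1,\dots,9d$ and $r+1,\dots,r+d$ \emph{special}, and put $\lambda_i=1$ for the other $r-9d$ indices. Give the $10d$ special indices the values
\[2,\ 4,\ \dots,\ 2^{10d-1},\ N,\]
where $N$ is chosen to make the sum of all entries $n$. Since $n-r=2n-k\geq2^{10d+1}$, we have $N\geq2^{10d}$. So distinct sets of special indices have distinct sums.

Let $I$ be the set of tuples $\iota=(i_1,\dots,i_d)$ with $i_t\in J_t\cup\{0\}$. For $\iota\in I$, form a type $\nu(\iota)$ from $\lambda$ as follows: for each $t$ with $i_t\neq0$, delete the entry $\lambda_{r+t}$ and add it to $\lambda_{i_t}$. We will use the following observation twice.
\begin{enumerate}
\item[($*$)] Up to permuting the nonspecial indices, there is only one way to distribute the indices of $\lambda$ among the entries of $\nu(\iota)$ so that each entry is the sum of the $\lambda_i$ assigned to it.
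\end{enumerate}
Indeed, the $r-9d$ entries equal to $1$ use up the nonspecial indices, and a set of special indices is determined by its sum.

\begin{lem}\label{lem:merge}
Let $\mu=\nu(\iota)$, and let $s$ be the number of nonzero entries of $\iota$. For every $\Gamma\subset(\PP^2)^{l(\mu)}$ as in Section 4, there is a subvariety $\Gamma^\sharp\subset B_\lambda$ of dimension $2r+d$ with
\[\cV_{\lambda*}\Gamma^\sharp=c\,[\Gamma]_\mu,\qquad c\geq1/n!.\]
Moreover, the general fiber of each projection $\Gamma^\sharp\to(\PP^2)^{r+1}$ has degree $O(\eps(\Gamma))$.
\end{lem}

\begin{proof}
Embed $(\PP^2)^{l(\mu)}$ in $(\PP^2)^{r+d}$ as the locus where $z_{r+t}=z_{i_t}$ whenever $i_t\neq0$. Then $\Gamma\cap U$ lands in $U'$, and its preimage in $B_\lambda$ is a $(\PP^1)^s$-bundle. Let $\Gamma^\sharp$ be the closure of this bundle. Its dimension is $l(\mu)+r+s=2r+d$.

By flatness, the part of $\cV_\lambda$ over $\Gamma^\sharp$ has pure dimension $k$ and each of its components dominates $\Gamma^\sharp$. So it maps into $X_\mu(\Gamma)$. It also maps onto $X_\mu(\Gamma)$. Indeed, a general member of $X_\mu(\Gamma)$ is curvilinear, and a curvilinear scheme of length $a+b$ is a limit of pairs of punctual schemes of lengths $a$ and $b$ on a smooth curve. Thus $\cV_{\lambda*}\Gamma^\sharp$ is a positive integer multiple of $X_\mu(\Gamma)$, which gives the first assertion.

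A nonempty general fiber of a projection $\Gamma^\sharp\to(\PP^2)^{r+1}$ is the closure of a $(\PP^1)^s$-bundle over an open part of a general fiber of a projection $\Gamma\to(\PP^2)^{r+1}$. The latter has degree $O(\eps(\Gamma))$, and the degree of $(\PP^1)^s$ in $B_\lambda$ does not depend on $\Gamma$. So the second assertion follows from Lemma \ref{lem:degree} for $B_\lambda\to(\PP^2)^{r+d}$ with $e=s$.
\end{proof}

Let $G_P$ be the fiber of the projection $B_\lambda\to(\PP^2)^r$ onto the first $r$ factors over a general point $P$, and let $S$ be the blow up of $\PP^2$ at the points of $P$. By Lemma \ref{lem:model}(1), the last $d$ coordinates lift to a morphism
\[\varphi\colon G_P\to S^d.\]
On $B_\lambda$, put $F_{t,0}=h_{r+t}$ and $F_{t,i}=E_{i,r+t}$ for $1\leq i\leq r$. These divisors restrict on $G_P$ to $\varphi^*\mathrm{pr}_t^*h$ and $\varphi^*\mathrm{pr}_t^*E_i$.

\begin{lem}\label{lem:pullback}
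For each $\iota\in I$, there is an integer $\kappa_\iota\neq0$ such that
\[\cV_\lambda^*T_{\nu(\iota)}=\kappa_\iota\,h_1^2\cdots h_r^2\,F_{1,i_1}\cdots F_{d,i_d}.\]
\end{lem}

\begin{proof}
The left side is represented by a $d$-cycle supported over the set \eqref{eqn:support}. Let $z$ be a point of that set. The points $p_{9d+1},\dots,p_r$ have multiplicity one in $\sum\lambda_iz_i$, so they are the nonspecial coordinates of $z$ in some order. The multiplicity of any other point determines which special coordinates are equal to it. Hence, up to a permutation of the nonspecial coordinates, \eqref{eqn:support} is the set on which $z_i=p_i$ for $i\leq r$, while $z_{r+t}=p_{i_t}$ if $i_t\neq0$ and $z_{r+t}$ lies on its own general line if $i_t=0$.

This set lies in $U'$. With $P=(p_1,\dots,p_r)$, its preimage in $B_\lambda$ is $\varphi^{-1}(M_1\times\dots\times M_d)$, where $M_t\subset S$ is $E_{i_t}$ or the line. Near this preimage, $\varphi$ is the blow up of the diagonals of $S^d$, by Lemma \ref{lem:model}(2). The product $\prod M_t$ meets the diagonals only where two of the lines cross, and it is transverse to them and to their intersections. So the preimage is smooth and irreducible of dimension $d$, and its class is $h_1^2\cdots h_r^2\prod F_{t,i_t}$. The permuted sets give the same class. This proves the formula for some integer $\kappa_\iota$.

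If $\kappa_\iota$ were zero, then $T_{\nu(\iota)}$ would vanish on the image of $\cV_{\lambda*}$. By Lemma \ref{lem:merge}, this would contradict Proposition \ref{prop:test}(3).
\end{proof}

We can now define $\Phi$. With the convention $E_0=h$, write
\[\mathbf{D}(g)=\sum_{\iota\in I}g_\iota\prod_t\mathrm{pr}_t^*E_{i_t},\qquad\text{and set}\qquad\Phi(g)=\sum_{\iota\in I}\frac{g_\iota}{\kappa_\iota}\,T_{\nu(\iota)}.\]
For a subvariety $Z\subset B_\lambda$ of dimension $2r+d$, take $P$ very general and let $Y(Z)=\varphi_*(Z\cap G_P)$. This is an effective $d$-cycle on $S^d$, possibly zero. Lemma \ref{lem:pullback} and the projection formula give
\begin{equation}\label{eqn:transfer}
\Phi(g)\cdot\cV_{\lambda*}Z=\mathbf{D}(g)\cdot Y(Z).
\end{equation}

\subsection{Nefness}
Call a type of length at least $r$ \emph{foreign} if it is not a coarsening of $\lambda$. For a positive integer $M$, put
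\[\eta_0=\sum_{\nu\text{ foreign}}M^{l(\nu)}\theta_\nu,\]
where the types are counted up to order. Constants implied by $O_M$ may depend on $M$, and the others do not.

\begin{prop}\label{prop:full}
If $M$ is large enough, there is a constant $C$ such that
\[(\Phi(g)+\eta_0)\cdot W\geq-C\,\delta\cdot W\]
for every full subvariety $W$ of dimension $k$ and every $g\in\cP_d$ with $\|g\|\leq1$ and $g\geq0$ on $\ZZ^d$.
\end{prop}

\begin{proof}
The class of $W$ is a positive multiple of some $[\Gamma]_\mu$. Put $l=l(\mu)$, $a=a(\Gamma)$, and $\eps=\eps(\Gamma)$. By Lemma \ref{lem:size}, it suffices to show that $(\Phi(g)+\eta_0)\cdot[\Gamma]_\mu\geq-O_M(\eps)$.

\emph{Case 1: $\mu$ is foreign.} By Proposition \ref{prop:test}(2), the term of $\eta_0$ indexed by $\mu$ contributes at least $M^la-O_M(\eps)$. The other types of length at least $l$ are not coarsenings of $\mu$, so they contribute $O_M(\eps)$ by Proposition \ref{prop:test}(1). The shorter types and $\Phi(g)$ contribute $O(M^{l-1}(a+\eps))$ by Lemma \ref{lem:size}. For $M$ large, the total is at least $-O_M(\eps)$.

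In the remaining cases $\mu$ is a coarsening of $\lambda$. Then no foreign type is a coarsening of $\mu$, so $\eta_0\cdot[\Gamma]_\mu=O_M(\eps)$. It remains to bound $\Phi(g)\cdot[\Gamma]_\mu$ from below.

\emph{Case 2: no $\nu(\iota)$ is a coarsening of $\mu$.} Then $\Phi(g)\cdot[\Gamma]_\mu=O(\eps)$ by Proposition \ref{prop:test}(1).

\emph{Case 3: some $\nu(\iota)$ is a coarsening of $\mu$.} By ($*$), the type $\mu$ is obtained from $\lambda$ by performing some of the additions which define $\nu(\iota)$. After reordering, $\mu=\nu(\iota')$ for some $\iota'\in I$. Take $\Gamma^\sharp$ and $c$ from Lemma \ref{lem:merge}. By \eqref{eqn:transfer} and Proposition \ref{prop:product},
\[c\,\Phi(g)\cdot[\Gamma]_\mu=\mathbf{D}(g)\cdot Y(\Gamma^\sharp)\geq-O\big(\eps_S(Y(\Gamma^\sharp))\big).\]
The class $\varphi^*\sum\mathrm{pr}_s^*A_0$ is the restriction of a fixed divisor $L$ on $B_\lambda$, namely a combination of the $F_{t,i}$. Thus
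\[\eps_S(Y(\Gamma^\sharp))=\sum_t\Gamma^\sharp\cdot h_1^2\cdots h_r^2\,h_{r+t}^2\cdot L^{d-2}.\]
This is $O(\eps)$ by (P1) and the last assertion of Lemma \ref{lem:merge}. Since $c\geq1/n!$, the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Fix $M$ as in Proposition \ref{prop:full}. Suppose that $g\geq0$ on $\ZZ^d$ and $\|g\|\leq1$, and put $\psi=\Phi(g)+\eta_0$. The norm of $\psi$ is bounded independently of $g$. Let $W\subset X$ be any $k$-dimensional subvariety, and take $W'$ from Proposition \ref{prop:approx}. Then $\delta\cdot W'\lesssim\delta\cdot W$, so
\[\psi\cdot W=\psi\cdot W'+O(\delta\cdot W)\geq-C\,\delta\cdot W'-O(\delta\cdot W)\geq-M'\,\delta\cdot W\]
for an integer $M'$ independent of $g$ and $W$. Set
\[\eta=\eta_0+M'\delta.\]
Then $\Phi(g)+\eta$ is nef for all such $g$. Taking $g=0$ shows that $\eta$ is nef, and scaling gives (1).

For (2), let $v\in\ZZ$. As nine general points vary, the plane curves $C_v$ of Lemma \ref{lem:nine} sweep out an irreducible hypersurface $\Gamma_v\subset(\PP^2)^9\times\PP^2$. Given $u\in\ZZ^d$, let $\Gamma_u\subset(\PP^2)^{r+d}$ be the subvariety on which the coordinates indexed by $J_t\cup\{r+t\}$ lie on $\Gamma_{u_t}$ for every $t$. These sets of indices are disjoint. So $\Gamma_u$ is a product of $d$ hypersurfaces and $r-9d$ planes. It has dimension $2r+d$ and meets $U$.

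Any set of $r+1$ indices omits only $d-1$ indices, so it contains some $J_t\cup\{r+t\}$. Hence $\eps(\Gamma_u)=0$. By Lemma \ref{lem:size} and Proposition \ref{prop:test}(1), we get $\eta\cdot[\Gamma_u]_\lambda=0$. The cycle $Y(\widetilde\Gamma_u)$ is the product of the strict transforms of the curves $C_{u_t}$. So \eqref{eqn:transfer} and Lemma \ref{lem:nine} give
\[(\Phi(g)+s\eta)\cdot[\Gamma_u]_\lambda=g(u)\]
for all $g$ and $s$. Since $[\Gamma_u]_\lambda$ is effective, this proves (2).
\end{proof}

\section{The nef and effective cones}

\begin{lem}\label{lem:enum}
Let $Y$ be a smooth complex projective variety. In any rational basis, $\Nef^j(Y)$ is enumerably defined.
\end{lem}

\begin{proof}
The property is independent of the rational basis, so choose a basis of $N^j(Y)$ consisting of subvarieties. These and $Y$ are defined over a finitely generated field $k_0$. Every component of the Hilbert scheme of $Y$ has a point over $\overline{k_0}$. So every effective class is represented by an effective cycle defined over a finite extension of $k_0$. One can list all such $j$-cycles by their equations, and one can compute their intersection numbers with the basis \cite[Lemma 8.7]{PTL}. The resulting integer vectors form the required set $\Sigma$.
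\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A rational linear section of a pointed, enumerably defined cone is again pointed and enumerably defined. So the condition is necessary by Lemma \ref{lem:enum}.

For the converse, take $d$ from Lemma \ref{lem:dioph} and put $c(m)=2^{10d+1}$. Then Theorem \ref{thm:poly} applies. Let $K\subset\RR^m$ be a pointed cone defined by a recursively enumerable set $\Sigma$, and let $Q$ be the polynomial of Lemma \ref{lem:dioph}. Since $K$ is closed and pointed, there is a rational linear form $\ell$ with $\ell(w)\geq|w|$ on $K$. For $w\in\RR^m$, put
\[g_w(u)=w\cdot v(u)+\ell(w)\,Q(u)\in\cP_d.\]
Choose an integer $C$ with $\|g_w\|\leq C|w|$ for all $w$, and define a rational linear map by
\[\Psi(w)=\Phi(g_w)+C\,\ell(w)\,\eta.\]

Suppose that $w\in K$ and $u\in\ZZ^d$. If $v(u)\in\Sigma$, both terms of $g_w(u)$ are nonnegative. If $v(u)\notin\Sigma$, then $\ell(w)Q(u)\geq|w|\,|v(u)|$, so again $g_w(u)\geq0$. As $C\ell(w)\geq\|g_w\|$, the class $\Psi(w)$ is nef by Theorem \ref{thm:poly}(1).

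Conversely, suppose that $\Psi(w)$ is nef. Then $g_w\geq0$ on $\ZZ^d$ by Theorem \ref{thm:poly}(2). Evaluating at the zeros of $Q$ gives $w\cdot v\geq0$ for all $v\in\Sigma$, so $w\in K$.

Thus $K=\Psi^{-1}(\Nef^k(\PP^{2[n]}))$. The kernel of $\Psi$ is a linear subspace of $K$, so $\Psi$ is injective.
\end{proof}

In this situation the transpose of $\Psi$ maps $\Eff_k(\PP^{2[n]})$ onto a dense subcone of the dual of $K$, and the dual of $K$ is the closed cone generated by $\Sigma$. This is the dual form of the theorem stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:cons}]
Part (1) follows from Lemma \ref{lem:enum} and Theorem \ref{thm:main}.

For an infinite recursively enumerable set $\Sigma_0\subset\ZZ$, let $K(\Sigma_0)\subset\cP_1\cong\RR^3$ be the cone of polynomials which are nonnegative on $\Sigma_0$. It is pointed and enumerably defined. So it equals $\Psi^{-1}(\Nef^k(\PP^{2[n]}))$ for a linear map $\Psi$, which we may scale to be integral.

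For (2), take $\Sigma_0$ to be undecidable. For $a\in\ZZ$, the integral class $\Psi(2(u-a)^2-1)$ is nef if and only if $a\notin\Sigma_0$. An algorithm for nefness would therefore decide membership in $\Sigma_0$.

For (3), take $\Sigma_0=\ZZ$. The real numbers $a$ with $(u-a)(u-a-1)\in K(\ZZ)$ are exactly the integers. So $K(\ZZ)$ is not semialgebraic. Linear sections and duals of semialgebraic cones are semialgebraic, so neither the nef cone nor the pseudoeffective cone is semialgebraic.

For (4), apply Theorem \ref{thm:main} to the cone
\[\{w\in\RR^3 : w_1\geq0,\ w_2\geq xw_1,\ w_3=0\}.\]
It is pointed. It is enumerably defined because the condition $w_2\geq xw_1$ can be replaced by the conditions $w_2\geq qw_1$ for $q$ in the given set of rational numbers. Scale the resulting map $\Psi$ to be integral, and take $\alpha=\Psi(1,0,0)$ and $\beta=\Psi(0,1,0)$. A noncomputable example is $x=\sum_{a\in\Sigma_0}4^{-a}$, where $\Sigma_0$ is an undecidable recursively enumerable set of positive integers.
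\end{proof}

\end{document}
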